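# The scaling limits of finitely based permutation classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the random permutons that are limits of uniform permutations avoiding a finite set of patterns. They are exactly those which avoid some pattern and whose expected pattern densities are computable in the limit. In particular, stable permutons occur for finitely based classes. Moreover, all such limits avoiding a given pattern come from one fixed finitely based class by forbidding a single further pattern. It follows that convergence to the Brownian separable permuton is undecidable.

The proof encodes computations in large grid classes, and shows that permutations carrying an incomplete computation are outnumbered by those carrying a complete one.

## 1. Introduction

Forbid finitely many patterns, and pick a large permutation uniformly among those that remain. This paper determines all limit shapes that can be obtained in this way.

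### 1.1. Permutation classes and their limits

For a set $B$ of patterns, $\mathrm{Av}(B)$ is the class of permutations avoiding every element of $B$. We call it *finitely based* if $B$ is finite and nonempty. A *permuton* is a probability measure on $[0,1]^2$ with uniform marginals [17]. We write $\widetilde{\mathrm{occ}}(\pi,\cdot)$ for the density of a pattern $\pi$ in a permutation or a permuton.

Consider a class with elements of every size, and let $\boldsymbol\sigma_n$ be uniform among those of size $n$. A random permuton $\boldsymbol\mu$ is the *limit of the class* if the rescaled diagram of $\boldsymbol\sigma_n$ converges to it in distribution. By [5, Theorem 2.5], this is equivalent to
$$\mathbb E[\widetilde{\mathrm{occ}}(\pi,\boldsymbol\sigma_n)]\longrightarrow\mathbb E[\widetilde{\mathrm{occ}}(\pi,\boldsymbol\mu)]\quad\text{for every }\pi. \tag{1}$$

Limits have been identified for several families of classes; see the survey [9].

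- Separable permutations converge to the Brownian separable permuton [4].
- Bassino, Bouvel, Féray, Gerin, Maazoun and Pierrot [5] proved that its biased versions $\boldsymbol\mu^{(p)}$ are the limits of many substitution-closed classes (see also [8]). Under other hypotheses on the simple permutations, they found a degenerate regime and a regime leading to *stable permutons*.
- Classes with a finite specification lead, under a connectivity assumption, to Brownian or X-shaped limits [6].
- Connected monotone grid classes converge to unions of segments [3], and square permutations to a random rectangle [10].

These results raise the question of what the complete list of limits is.

### 1.2. Our results: the list of limits

We say that $\boldsymbol\mu$ *avoids* $\tau$ if $\widetilde{\mathrm{occ}}(\tau,\boldsymbol\mu)=0$ almost surely. Number the programs by $e\geq1$, and let $f_e(\pi,s)$ be the partial rational-valued function computed by program $e$. We say that $e$ *describes* $\boldsymbol\mu$ if $f_e$ is total and
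$$\lim_{s\to\infty}f_e(\pi,s)=\mathbb E[\widetilde{\mathrm{occ}}(\pi,\boldsymbol\mu)]\quad\text{for every }\pi.$$
No rate of convergence is required. If such a program exists, $\boldsymbol\mu$ is *limit computable*.

By (1), the limit of a finitely based class avoids a pattern and is limit computable. There is no other obstruction.

**Theorem 1.1 (Main theorem).** *A random permuton is the limit of a finitely based class if and only if it avoids some pattern and is limit computable.*

Call a real number limit computable if it is the limit of a computable sequence of rationals.

**Corollary 1.2.**

1. *The permuton $\boldsymbol\mu^{(p)}$ is the limit of a finitely based class if and only if $p$ is limit computable.*
2. *A stable permuton of limit computable index, driven by a limit computable permuton that avoids a pattern, is the limit of a finitely based class.*
3. *If a decidable subset of a proper class has a limit, then some finitely based class has the same limit.*

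*Proof.* The permuton $\boldsymbol\mu^{(p)}$ avoids $2413$. Its expected densities are explicit polynomials in $p$, and that of $12$ is $p$ [5, Definition 5.1]. The formula of [5, Theorem 7.6] shows that the stable permuton is limit computable and avoids every simple pattern avoided by the driving permuton. The last item follows from (1). ∎

### 1.3. Our results: a universal class

Theorem 1.1 follows from a stronger statement, in which one pattern acts as the program.

**Theorem 1.3.** *For every pattern $\tau_0$ there are a finite set $B_0$ and a computable sequence of patterns $(\pi_e)_{e\geq1}$ with the following property. If $e$ describes a random permuton $\boldsymbol\mu$ avoiding $\tau_0$, then $\boldsymbol\mu$ is the limit of $\mathrm{Av}(B_0\cup\{\pi_e\})$.*

**Corollary 1.4.** *There is a finite set $B_0$ for which no algorithm decides, given $\pi$, whether the limit of $\mathrm{Av}(B_0\cup\{\pi\})$ is the Brownian separable permuton or the diagonal, even under the promise that it is one of the two.*

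*Proof.* Take $\tau_0=2413$. Given a Turing machine, let $f_e(\cdot,s)$ return the densities of the diagonal if the machine halts within $s$ steps, and the expected Brownian densities otherwise. ∎

Theorem 1.1 is modelled on characterizations by computability in symbolic dynamics: of entropies by Hochman and Meyerovitch [16], of limit measures of cellular automata [15], and of ground states [14]. For permutations, the closest work we know is by Garrabrant and Pak [13]. They encode computations in the *parity* of the counting sequences of finitely based classes, which gives no information on a typical element.

Our sets $B_0$ are very large and our classes are not substitution-closed. The problem remains open for finitely based substitution-closed classes and for a single forbidden pattern.

### 1.4. Outline of the proof

Forbidden patterns can exclude an error in a computation. They cannot force the computation to be present, because a class is closed under deleting points. We obtain its presence by counting.

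**Step 1: Diagrams.** We encode a computation in a sparse coloured matrix. Most of its cells lie along a permutation chosen from a list approximating $\boldsymbol\mu$.

**Step 2: Counting.** We fill the cells with permutations having a bounded number of runs. Cells in a common row or column interleave, which creates entropy; this is the mechanism behind Bevan's formula for growth rates of grid classes [7]. A missing cell loses entropy, so typical permutations have complete rows and columns. Each matrix has one intended defect, at the end of a tail of geometrically decreasing mass. This makes large matrices dominate.

**Step 3: Removing colours.** Coloured points are replaced by intervals containing a marker. The square-root singularity found in [5] lets us make unmarked intervals as rare as we wish. Finiteness of the basis rests on pin sequences, as in Brignall's work on wreath products [11].

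### 1.5. Organization of the paper

Section 2 carries out Step 1, Sections 3–5 Step 2, and Section 6 Step 3. Theorem 1.3 is proved in Section 7. Appendix A collects standard facts and two elementary lemmas.

Permutations are viewed as point sets. The *rectangle* of a set of points is the product of its range of positions and its range of values. The set is an *interval* if it contains every point whose position or value lies in the corresponding range. A permutation of size at least $4$ is *simple* if its only intervals are trivial. *Runs* are maximal increasing factors. The *inflation* $\kappa[\beta]$ replaces each point $x$ of $\kappa$ by an interval with pattern $\beta_x$.

## 2. Coding permutons by diagrams

We fix $\tau_0$. Replacing it by a larger pattern, we assume that it is simple.

### 2.1. Approximating lists

Suppose $f_e(\pi,s)$ is defined for all $|\pi|\leq s$. Let $L_{e,s}=(\alpha_1,\dots,\alpha_s)$ be the lexicographically first $s$-tuple of $\tau_0$-avoiding permutations of size $s$ that minimizes
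$$\sum_{|\pi|\leq s}\frac{1}{2^{|\pi|}|\pi|!}\min\Big(1,\Big|\frac1s\sum_i\widetilde{\mathrm{occ}}(\pi,\alpha_i)-f_e(\pi,s)\Big|\Big).$$

**Lemma 2.1.** *If $e$ describes $\boldsymbol\mu$ and $\boldsymbol\mu$ avoids $\tau_0$, then $\frac1s\sum_i\widetilde{\mathrm{occ}}(\pi,\alpha_i)\to\mathbb E[\widetilde{\mathrm{occ}}(\pi,\boldsymbol\mu)]$ for every $\pi$.*

*Proof.* Sample a permutation of size $s$ from each of $s$ independent copies of $\boldsymbol\mu$. These avoid $\tau_0$ almost surely. By the law of large numbers, the displayed sum for this tuple tends to $0$ in expectation. Hence so does the minimum. ∎

### 2.2. Layouts

We code a permutation $\alpha$ of size $s$ by a *group* of $s$ consecutive *slots* on a tape, of lengths $\alpha^{-1}(1),\dots,\alpha^{-1}(s)$. The symbols indicate both ends of every slot, group and list, and distinguish the slot of length $s$.

Fix a Turing machine with a one-sided tape and the following behaviour. Started with a single mark at position $e$, it writes the codes of $L_{e,1},L_{e,2},\dots$ from left to right on a separate track, as long as they are defined.

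Suppose that $L_{e,s}$ is the last list completed after $W-2$ steps, where $s\geq1$ and $W\geq e$. The *tableau* of $(W,e)$ is an array of *sites*, with $W$ sites per line. It consists of blocks $Q_0,\dots,Q_s$ of $W$ lines each.

- The first line of $Q_0$ carries no tape. The other lines show the configurations at times $0,\dots,W-2$.
- In the last of these lines, the sites carrying $L_{e,s}$ are *active*. The last site of $Q_0$ is never active.
- For $k\geq1$, the first $k$ sites of $Q_k$ form its *name*.

We write $a^+$ for the site after $a$ in reading order, and $a^\uparrow$ for the site at the same place on the next line.

Each site has a *label* from a finite alphabet. It records the information above and the *border type* of the site: whether it is first or last in its line, and whether that line is first or last in the array. Labels also indicate the first and last blocks, the extreme lines and the diagonal of each block, and the first $k$ sites of every line of $Q_k$. In the last line of $Q_0$ they include the run of a finite automaton locating the last complete list.

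As usual for tilings, all of this is checked by finitely many constraints on windows of bounded size. The diagonals force blocks to be square, and the name grows by one from each block to the next. A rectangular array satisfying the constraints is a tableau, except that the number $s'\geq1$ of blocks after $Q_0$ may differ from $s$.

The *horizontal order* of the sites is the reading order. A *vertical order* is a linear order satisfying the rules below. The *partner* $r(b)$ of a site $b\notin Q_0$ is the site $r\in Q_0$ such that $b$ lies vertically between $r$ and $r^+$.

- **(V1)** Each block is ordered as in reading order. The first and last sites of $Q_0$ are the lowest and highest of all sites.
- **(V2)** All partners are active and lie in one group.
- **(V3)** A site $b$ of a name is first (last) in that name if and only if $r(b)$ is first (last) in its slot. It is in the last block if and only if this slot is distinguished.
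- **(V4)** If $b,b^+\in Q_k$ with $k\geq1$, then $r(b^+)=r(b)^+$ when $b^+$ is in the name, and $r(b^+)=r(b)$ otherwise.

These rules put $Q_k$ at the slot of length $k$. They force $s'=s$ and leave exactly one order for each group $i\in\{1,\dots,s\}$. The tableau with this order is the *layout* $(W,e,i)$. Its blocks $Q_1,\dots,Q_s$ form the pattern $\alpha_i$, and its labels do not depend on $i$.

A *universal statement* asserts, for all tuples of sites of a fixed length, a Boolean combination of conditions on their labels, the two orders, and the relations $b=a^+$ and $b=a^\uparrow$.

**Lemma 2.2 (Rigidity of layouts).**

1. *There are finitely many universal statements, true in all layouts, with the following property. Take a finite nonempty labelled set with two linear orders and partial injections $+,\uparrow$, whose images and preimages exist exactly as the border types prescribe. If it satisfies the statements, it is a layout.*
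2. *Two vertically consecutive sites $a,a'$ belong to a set of boundedly many sites, every embedding of which in a layout keeps $a,a'$ vertically consecutive.*

*Proof.* (1) Require that $a^+$ is immediately to the right of $a$, that a site without successor is rightmost, and that the border types of neighbours are consistent. Require that $\uparrow$ sends the beginning of a line to the beginning of the next, commutes with $+$, and preserves ends of lines. This forces a rectangular array. Add the window constraints and (V1)–(V4). Rule (V2) is universal because it says that partners are active and that no end of a group separates two of them.

(2) If $a$ or $a'$ is outside $Q_0$, let $r$ be its partner and take $\{a,a^+,a',r,r^+\}$. This suffices, since the sites between $r$ and $r^+$ consist of one name site, followed by the rest of its block if the name ends there.

Otherwise $a'=a^+$, and we must certify that $a$ is not a partner. If $a$ is inactive, its label does so. If it is active, add a site $b\notin Q_0$, the sites $r(b)$ and $r(b)^+$, and an end of a group separating $a$ from $r(b)$. ∎

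### 2.3. Diagrams

We turn a layout into a matrix $M(W,e,i)$, called a *diagram*. Its occupied entries are its *cells*.

Each site $a$ gives $53$ consecutive columns $(a,x)$, $0\leq x<53$, the sites being taken in horizontal order. Immediately after $(a,x)$ we insert a *shadow* column $(\hat a,x)$. Both have the same *index*, namely the rank of $(a,x)$ among non-shadow columns. Rows are defined likewise from the vertical order.

For sites or shadows $u,v$ and $j\in\{0,1,2\}$, the *link* $[u,v]_j$ consists of the cells in
$$\text{column }(u,x)\text{ and row }(v,\,2x+4h\bmod 53),\qquad 0\leq x<53,\quad 4j\leq h\leq4j+3.$$
It has four cells in each column of $u$ and each row of $v$, and it is connected through shared rows and columns.

Let $a_1,\dots,a_t$ be the sites in reading order. The diagram contains:

- the *main* links $[a,a]_0$, $[a,a^+]_0$ and $[a,a^\uparrow]_0$, whenever defined, whose cells have *mass* $1$;
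- the *tail* $[a_1,\hat a_1]_1,[\hat a_1,\hat a_1]_2,[\hat a_1,\hat a_2]_2,[\hat a_2,\hat a_2]_2,\dots,[\hat a_t,\hat a_t]_2$, whose cells have masses $2^{-1},2^{-2},\dots,2^{-2t}$ respectively.

There are thus three kinds of main links and three kinds of tail links. The *colour* of a cell records $x$, $h$ and the kind of its link. For $[a,a]_0$ it also records the label of $a$. For other main links it records both border types, and whether the second site is the marked site at time $0$. The set $\mathcal A$ of colours is finite.

Let $p_c$ be the mass of a cell of colour $c$ divided by the mass of its row. Define $q_c$ in the same way for columns, treating the columns of $\hat a_t$ as if the tail continued. These rationals depend only on $c$ and are at most $1/4$.

**Lemma 2.3.**

1. *Cells in a row or column have distinct colours. In each row $\sum p_c=1$. In each column $\sum q_c=1$, except in those of $\hat a_t$, where the sum is $2/3$.*
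2. *Two cells whose row indices and column indices both differ by at most $1$ are equal.*
3. *There is a simple permutation $\tau$ such that, in every diagram, the cells of any one colour avoid $\tau$.*

*Proof.* Item 1 is immediate.

In item 2, the differences of indices satisfy $\Delta y\equiv2\Delta x+4\Delta h\pmod{53}$ with $|\Delta h|\leq11$. The congruence is therefore an equality, which forces $\Delta y=\Delta x=\Delta h=0$. Two indices and $h$ determine the cell.

For item 3, the maps $+$ and $\uparrow$ preserve the horizontal order. So the cells of one colour form a pattern of the permutation defined by the two orders on sites. That permutation is the union of an increasing sequence and a $\tau_0$-avoiding one. Apply (F2) of Appendix A. ∎

## 3. Coloured permutations and their decomposition

Let $d$ be a large integer such that all numbers
$$d_c=d\,p_cq_c$$
are integers, at least $|\tau|$. Its value is fixed in Section 4.

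In a *coloured permutation*, each point has a colour in $\mathcal A$ or is *blank*. A *gridding* by a diagram assigns the points to cells so that:

- points in different rows, or different columns, are ordered accordingly;
- the points in a cell of colour $c$ are blank or of colour $c$, and form at most $d_c$ runs.

Cells may be empty. Let $\mathcal G$ be the set of coloured permutations having a gridding. It is closed under deleting points, erasing colours, and replacing a point by an increasing interval of the same colour. By (F2), its elements avoid a simple pattern $\tau_1$ depending on $d$.

Let $\mathcal G_K$ consist of the coloured permutations whose subsets of size at most $K$ all lie in $\mathcal G$. In Sections 3–5, *bounded* means bounded in terms of $\tau_0$ and $d$. We take $K$ larger than $|\tau_1|$ and than all bounded sets used in these sections. Each such subset of $\kappa\in\mathcal G_K$ then has a gridding, which we call *local*.

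### 3.1. Boxes

Fix $\kappa\in\mathcal G_K$, and let $\kappa_c$ be the permutation formed by its points of colour $c$. A *box* is a maximal interval of $\kappa_c$ among those that are inflations of a simple permutation containing $\tau$. Coloured points outside all boxes are *loose*. By (F4), boxes are disjoint, and contracting them turns $\kappa_c$ into a $\tau$-avoiding permutation.

**Lemma 3.1 (Frames).** *A box $X$ of colour $c$ has a bounded subset $F_X$, its frame, which has the same rectangle and contains both points of each descent of $X$. Every gridding of a set containing $F_X$ puts $F_X$ in one cell. The set $\overline X$ of all points in the rectangle of $X$ has at most $d_c$ runs, and the points of $\overline X\setminus X$ are blank.*

*Proof.* Choose an occurrence $S$ of $\tau$ with its points in different parts of the inflation $X$. The smallest interval of $\kappa_c$ containing $S$ is $X$. Apply Lemma A.1 in $\kappa_c$ with $h=d$ to obtain $S'$.

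In a gridding, the points of colour $c$ in a cell form an interval among the points of that colour. Since $\tau$ is simple, Lemma 2.3(3) puts $S$ in one cell, and hence also $S'$. Thus $S'$ has fewer than $d$ descents, so it has the same rectangle as $X$.

Adding any $2d$ points of this rectangle to $S'$ and taking a local gridding proves the claims about $\overline X$. Finally, add the descents of $X$ to $S'$ to form $F_X$. ∎

A box is *full* if it has exactly $d_c$ runs. We then call $\overline X$ a *filled box*. Boxes of one colour have disjoint ranges of positions, and each has a descent. A cell therefore contains fewer than $d$ frames, and the frame of a full box shares its cell with no other frame. In particular, filled boxes are disjoint. Blank points outside all filled boxes are *stray*.

### 3.2. Strips and letters

A *row strip* consists of the points whose values lie in one connected component of the union of the value ranges of the boxes. Each remaining point forms a row strip by itself. *Column strips* are defined likewise, and what follows applies to them with $q_c$ in place of $p_c$.

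Frames with overlapping value ranges are gridded in the same row. Hence a strip has at most $d|\mathcal A|$ boxes, since a connected subfamily of $d|\mathcal A|+1$ boxes could not be gridded. Grid all its frames together with one point of each colour present. This shows that the strip has at most one full box of each colour, and that $\sum p_c\leq1$ over the colours present. The strip is *complete* if equality holds.

We give each point a *letter* in its row strip.

- A coloured point gets its colour, and a blank point of a filled box gets the colour of the box.
- In an incomplete strip, stray points get a new letter $*$.
- In a complete strip, add a stray point $w$ to the set gridded above. The colours present exhaust the row, so $w$ falls in a cell of one of these colours. Choose such a gridding and give $w$ that colour as its letter.

**Lemma 3.2.** *Let $X$ be a full box of colour $c$ and $w$ a stray point. If $w$ has row letter $c$ and lies in the value range of $X$, it is below the leftmost point of $X$ or above the rightmost one. If $w$ has column letter $c$ and lies in the position range of $X$, it is horizontally between the two points of a descent of $X$.*

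*Proof.* Some gridding puts $w$ in the cell of $F_X$, which already has $d_c$ runs. The point $w$ is outside the rectangle of $F_X$, so in any other location it would create a further descent. ∎

## 4. Counting coloured permutations

For $0<\eta\leq1/2$, set
$$\mathrm{wt}(\kappa)=d^{-|\kappa|}\,\eta^{\#\text{blank points}}\,(1-\eta)^{\#\text{coloured points}}.$$
Let $D(\kappa)$ be the number of filled boxes plus the number of points outside them.

We use two kinds of words. The probability of a word is the product of the probabilities of its letters.

- The *word of a strip* lists its letters in order. Its alphabet consists of the colours present, with probabilities $p_c$ or $q_c$. If the strip is incomplete, four more letters share the missing probability equally: $*$ and three letters that never occur.
- The *word of a filled box* lists its points from bottom to top, recording for each its run and whether it is blank. Blank letters have probability $\eta/d_c$, and the others $(1-\eta)/d_c$. This word determines the filled box.

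Every strip alphabet has at least four letters, with probabilities bounded below independently of $d$.

**Proposition 4.1.** *If $d$ is large enough, there are $\delta,\eta_0>0$ such that, for all $\eta\leq\eta_0$,*
$$\sum_{\kappa\in\mathcal G_K}\mathrm{wt}(\kappa)\exp(\delta D(\kappa))<\infty.$$

*Proof.* The letter $C$ denotes constants depending only on $\tau_0$.

**First step: an encoding.** The *objects* of $\kappa$ are its filled boxes, other boxes, loose points and stray points. Say there are $m_1$ filled boxes, $m_2$ other boxes and loose points, and $j$ stray points. We record the following data.

1. The *outline*: the coloured pattern formed by one point from each object, taken coloured for boxes. We annotate it with the set of full boxes, the partitions into strips, and the two letters of each stray point. In each direction we also record the box, if any, whose colour is the letter of the stray point and whose range contains it.
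2. The word of each filled box and the pattern of each other box. For a stray point assigned to a box in item 1, we record the gap between consecutive values or positions of the (filled) box in which it falls.
3. The words of all strips.

Items 1 and 2 order the points with a given letter in a strip, and item 3 interleaves the letters. So the data determine $\kappa$.

In an outline each colour avoids $\tau$, and the blank points avoid $\tau_1$. A box assigned to a stray point is the nearest of its colour on one side or the other. By (F1) and (F2), there are at most $C^{m_1+m_2+j}L^j$ annotated outlines, where $L$ depends on $d$.

Recall that $1/d=p_cq_c/d_c$. Hence $\mathrm{wt}(\kappa)$ is at most the product of the probabilities of all the words, a factor $d_c^{-N}$ for each non-full box or loose point of size $N$, and a factor $C\eta$ for each stray point.

**Second step: the boxes.** The outline orders the stray points, so in item 2 only the multiset of gaps matters. The number of multisets of size $k$ from $G$ gaps is at most $\delta^{-k}(1-\delta)^{-G}$. We charge $\delta^{-2}$ to each stray point, and $(1-\delta)^{-G}$ to a box with $G$ available gaps.

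A non-full box or loose point of size $N$ has at most $d_c-1$ runs, and $G\leq2N$. By Lemma A.2, the sum of $d_c^{-N}$ over such objects is at most some $\varepsilon_d$ tending to $0$. There are at most $(d_c-1)^N$ of size $N$. So for $\delta$ small in terms of $d$, the sum with the extra factor $\exp(\delta N)(1-\delta)^{-2N}$ is at most $2\varepsilon_d$.

For a filled box, let $A$ and $A'$ be the lengths of the shortest prefix and suffix of its word containing every coloured letter. They exist because each run of $\overline X$ contains one run of $X$. Lemma 3.2 gives $G\leq d+2(A+A')$. For a random word, $A$ and $A'$ have exponential tails, uniformly in its length and in $\eta\leq1/2$. Thus, for small $\delta$, the words of filled boxes of any given size contribute at most $2$, including the factor $\exp(\delta)(1-\delta)^{-G}$.

**Third step: the strips.** Fix the outline and the sizes of the non-full boxes, and let $\mathbf N$ be the vector of sizes of the filled boxes. These data fix the letter counts in every strip. Summing over the words of row strips gives a product $P(\mathbf N)$ of multinomial probabilities. Columns give a product $Q(\mathbf N)$.

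For words of length $\ell$ on a strip alphabet, every multinomial probability is at most $C\ell^{-3/2}$. The sum of their squares therefore has the same bound. A strip containing a full box has length at least $d/C$, and its letter counts determine the sizes of its filled boxes. There are at least $m_1/|\mathcal A|$ such row strips. For large $d$ we get
$$\sum_{\mathbf N}P(\mathbf N)^2\leq(Cd^{-1/2})^{m_1/|\mathcal A|}.$$
The same bound holds for $\sum Q^2$ and, by Cauchy–Schwarz, for $\sum PQ$.

The sum in the statement is thus at most
$$\sum_{m_1,m_2,j}\big(Cd^{-1/(2|\mathcal A|)}\big)^{m_1}(C\varepsilon_d)^{m_2}(CL\eta\delta^{-2})^j.$$
It converges if we choose $d$, then $\delta$, then $\eta_0$. ∎

We now fix $d,K,\delta$ and $\eta_0$, and assume $\eta\leq\eta_0$.

**Definition 4.2.** An element $\kappa$ of $\mathcal G_K$ is *$n$-regular* if $n^{0.9}\leq|\kappa|\leq n$, if $D(\kappa)\leq n^{0.1}$, and if the following holds. In every factor of the word of a strip or a filled box, each letter count is within $n^{0.6}$ of the length of the factor times the probability of the letter.

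**Corollary 4.3.** *The elements of $\mathcal G_K$ with size in $[n^{0.9},n]$ that are not $n$-regular have total weight $O(\exp(-\delta n^{0.1}))$.*

*Proof.* Proposition 4.1 handles $D>n^{0.1}$. Otherwise, the data other than the words, together with the lengths of the words, can be chosen in $\exp(O(n^{0.1}\log n))$ ways. For each choice, Hoeffding's inequality bounds the probability that some factor is unbalanced by $n^{O(1)}\exp(-2n^{0.2})$. ∎

## 5. The structure of regular permutations

**Proposition 5.1.** *For large $n$, every $n$-regular $\kappa$ has a gridding by a diagram $M(W,e,i)$ with the following properties, uniformly in $\kappa$.*

1. *For some $N\geq n^{0.8}/2$, every main cell contains a filled box of size $(1+o(1))N$.*
2. *There are $O(N)$ other points in total.*
3. *$W\to\infty$ as $n\to\infty$.*

*Proof.* **First step: large boxes have all their neighbours.** Suppose a strip contains a filled box of size at least $n^{0.7}$. Each letter of its alphabet then occurs more than $n^{0.1}$ times. So the strip is complete and has a full box of each of its colours. A local gridding sends their frames onto all cells of a row or column. The sizes of the filled boxes are proportional to the masses of these cells, up to $O(n^{0.6})$.

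Let $N\geq n^{0.8}/2$ be the largest size of a filled box. A box of this size has a main colour, because each tail cell shares a row or column with a cell of twice its mass. Let $\mathcal X$ be the set of full boxes of main colours reachable from it through such boxes and shared strips. Paths of length at most $n^{0.1}$ suffice, so by induction all these filled boxes have size $N+O(n^{0.7})$.

Two full frames never share a cell, so we obtain:

> $(\star)$ Take boundedly many strips meeting $\mathcal X$. Any gridding of a set containing their frames sends them, injectively and in order, to rows and columns of a diagram. It maps the full boxes of each strip bijectively to the cells of its image.

**Second step: recovering a layout.** Links are connected and of bounded size. By $(\star)$, the boxes of $\mathcal X$ of any one kind therefore split into copies of links. Each strip meeting $\mathcal X$ meets exactly one copy of kind $[a,a]_0$. Call these copies sites.

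Again by $(\star)$, the strips of different sites are not interlaced, and each other copy joins the columns of one site to the rows of another. We obtain a labelled set with two orders and two partial injections, whose images and preimages exist as the border types prescribe. Each bounded part of it embeds in a layout. By Lemma 2.2(1) it is a layout, and $\mathcal X$ is arranged as the main cells of its diagram $M$.

**Third step: gridding every point.** In each strip meeting $\mathcal X$, choose a reference point in the frame of a box of $\mathcal X$. For a point $w$ of $\kappa$, let $x$ count the column reference points weakly to its left, and $y$ the row reference points weakly below it. A cell of $M$ is *near* $w$ if its indices lie in $\{x,x+1\}\times\{y,y+1\}$. By Lemma 2.3(2), at most one cell is near $w$.

Form a bounded set $\Omega(w)$ of sites as follows. Take the sites owning rows $y$ and $y+1$, their preimages under $+$ and $\uparrow$, and the horizontal neighbours of all these. If the two rows belong to different sites, add the set of Lemma 2.2(2).

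Consider any gridding, by a diagram $M'$, of a set containing $w$ and all frames in the strips of $\Omega(w)$. It embeds $\Omega(w)$ in the layout of $M'$. Rows $y$ and $y+1$ go to rows with consecutive indices. If only one of them exists, it goes to the corresponding extreme index, by (V1).

The cell of $w$ in $M'$ thus belongs to a link ending at the image of a site owning one of these rows, or at its shadow. All such links are images of links of $M$. So this cell is the image of a cell $z$ of $M$, of the same colour and with row index $y$ or $y+1$.

Let $u$ be the column index of $z$. The reference points of columns $u-1$ and $u+1$, when they exist, are in the gridded set, and $w$ lies between them. Hence $z$ is near $w$.

Assign every point to its near cell. Each condition in the definition of a gridding involves at most $2d$ points. It holds because one local gridding accommodates these points and all frames of their sets $\Omega(w)$, and places each point in the image of its near cell. We have gridded $\kappa$ by $M$, and item 1 holds.

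**Fourth step: the tail.** By the first step, a filled box of size at least $n^{0.7}$ in the tail has a neighbour at least $3/2$ times larger in the preceding link, or in a main cell. So a filled box in the $k$-th tail link has size at most $\max(n^{0.7},(2/3)^kN)$. As $D(\kappa)\leq n^{0.1}$, item 2 follows.

If $W$ stayed bounded, we could follow the whole tail using the first step. We would find a complete strip in a column of $\hat a_t$, contrary to Lemma 2.3(1). This proves item 3. ∎

## 6. Back to permutations

### 6.1. Beads

Let $g$ be large. By (F1), we can choose distinct simple permutations $\Gamma_c$, $c\in\mathcal A$, of size $g$, all containing $\tau_1$. An occurrence of $\Gamma_c$ is a *flag* of colour $c$.

A *blank bead* is a permutation with no simple pattern of size at least $g$. A *bead of colour $c$* is obtained from a blank bead by inflating one point into $\Gamma_c$. Its flag is its only simple pattern of size at least $g$.

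Let $T(z)$ count the blank beads that are $\oplus$-indecomposable. The $\oplus$-indecomposable beads of a given colour are then counted by $z^gT'(z)$.

Blank beads form a substitution-closed class with finitely many simple permutations. Let $S$ be the polynomial counting these. By [5, Propositions 4.1 and 5.8],
$$T=z+\Lambda(T),\qquad\Lambda(u)=\frac{u^2}{1-u}+S\Big(\frac u{1-u}\Big).$$
Moreover, $T$ has a square-root singularity at its radius of convergence $\rho_0$, and $u_0=T(\rho_0)$ satisfies $\Lambda'(u_0)=1$.

In particular $S'(u_0)\leq1$, so (F1) implies $u_0\to0$ as $g\to\infty$. Fix $g$ with $du_0\leq\eta_0$. Since $T'$ diverges at $\rho_0$, there is $\rho<\rho_0$ such that
$$T(\rho)+\rho^gT'(\rho)=1/d.$$
Set $\eta=dT(\rho)\leq\eta_0$. From now on, $\kappa[\beta]$ denotes an inflation by beads of matching colours, blank for blank points. Summing over $\oplus$-indecomposable beads gives
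$$\sum_\beta\rho^{|\kappa[\beta]|}=\mathrm{wt}(\kappa). \tag{2}$$

### 6.2. The universal class

The permutations $\kappa[\beta]$ with $\kappa\in\mathcal G$ form a class $\mathcal I$. Since $\kappa$ avoids $\tau_1$, every flag of $\kappa[\beta]$ is the flag of one of its beads.

For a large integer $K'$, let $B_0$ be the set of permutations of size at most $K'$ outside $\mathcal I$. Put $\mathcal U=\mathrm{Av}(B_0)\supseteq\mathcal I$.

**Proposition 6.1.** *If $K'$ is large enough, every $\sigma\in\mathcal U$ equals $\kappa[\beta]$ for some $\kappa\in\mathcal G_K$ and $\oplus$-indecomposable beads $\beta$.*

*Proof.* Flags are intervals in $\mathcal I$, and hence in $\sigma$. Being simple, they are disjoint. An interval of $\sigma$ that is not a bead contains two flags, or a simple pattern of size $g$ or $g+1$ that is not a flag, by (F3). So at most $2g$ points witness that it is not a bead.

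Partition $\sigma$ into as few intervals as possible, each a bead and none splitting a flag. Represent each part by its flag if it has one, and by any one point otherwise.

We claim that the smallest interval $J$ containing the representatives of two parts $I,I'$ is not a bead. Suppose it were. A simple pattern in $J\cup I\cup I'$ has two points in one of these three intervals, so it lies in that interval. All flags of the union lie in $J$, so the union is a bead. Removing it from any other part leaves an interval or nothing. We would obtain a partition with fewer parts, which proves the claim.

Now select at most $K$ parts. For each pair, apply Lemma A.1 to their representatives with $h=g+1$. If the resulting set has the rectangle of $J$, add witnesses that $J$ is not a bead. Otherwise the set already contains a simple pattern larger than $g$.

The union of these sets has size bounded in terms of $K$ and $g$. For large $K'$ it is therefore of the form $\kappa'[\beta']$ with $\kappa'\in\mathcal G$. Each representative lies in one bead of $\beta'$, and a flag lies in a bead of its colour. No bead contains two representatives, since it would then contain the whole set built for that pair.

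The coloured pattern of the selected parts is thus obtained from $\kappa'$ by deleting points and erasing colours. So the parts form an element of $\mathcal G_K$. Splitting beads into their $\oplus$-components preserves this, by the closure properties of $\mathcal G$. ∎

## 7. Proof of Theorem 1.3

### 7.1. The pattern selecting the program

Take a diagram with $W>e$ whose program is *not* $e$, and consider the links
$$[a_k,a_k]_0\ \ (k\leq e),\qquad[a_k,a_{k+1}]_0\ \ (k<e),\qquad[a_e,a_e^\uparrow]_0.$$
The colours and relative positions of their cells depend only on $e$. Draw rows and columns with unit width. In each of these cells, of colour $c$, draw the segments from $((r-1)/d_c,0)$ to $(r/d_c,1)$, for $1\leq r\leq d_c$. On the $r$-th segment put points of colour $c$ at heights
$$\frac1{d_c}\Big(j-\frac r{d_c+1}\Big),\qquad1\leq j\leq d_c.$$
Break ties between cells by small rational moves along the segments, and inflate each point into its flag. The result is $\pi_e$, which is computable from $e$.

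The points in one cell contain every pattern of size $d_c$, and hence $\tau$. They also form a simple permutation. Indeed, values at adjacent positions differ by at least $d_c$, so an interval with two points meets every run. It then contains the second run, and hence the first and last points.

**Lemma 7.1.** *If $\kappa$ is gridded by a diagram with program $e$, then $\kappa[\beta]$ avoids $\pi_e$. If $n$ is large, $\kappa$ is $n$-regular, and the diagram of Proposition 5.1 has another program, then $\kappa[\beta]$ contains $\pi_e$.*

*Proof.* An occurrence of $\pi_e$ in $\kappa[\beta]$ gives an occurrence in $\kappa$ of the coloured point set above. By Lemma 2.3(3), the points drawn in one cell are gridded in one cell. Sets drawn in a common row or column have overlapping ranges, so they stay in a common row or column. Following the links from the first site, we find that $a_e^\uparrow$ is unmarked. Hence the program is not $e$.

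For the second claim, rescale each strip to unit width. Consider the $u$-th lowest point of a main filled box, and let $r$ be its run. By regularity of the box word and the two strip words, its coordinates are
$$\Big(\frac{r-1+u/N}{d_c},\ \frac uN\Big)+o(1).$$
Every factor of length $n^{0.7}$ of the box word contains every coloured letter. So each point of each segment is within $o(1)$ of a point of the right colour. As $W>e$ for large $n$, the claim follows. ∎

From now on, $e$ describes a permuton $\boldsymbol\mu$ avoiding $\tau_0$. We write $\mathcal C=\mathrm{Av}(B_0\cup\{\pi_e\})$, a class containing all increasing permutations. The index $s=s(W)$ of the last completed list tends to infinity with $W$.

### 7.2. A lower bound

Give probability $d\rho^{|\beta|}$ to each $\oplus$-indecomposable bead that is blank or of colour $c$. The law of its size does not depend on $c$. It has exponential tails and charges $1$ and $2$. Let $\lambda$ be its mean.

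**Lemma 7.2.** *We have $|\mathcal C_n|\rho^n\geq\exp(-O(\log^4n))$, where $\mathcal C_n$ is the set of elements of size $n$.*

*Proof.* Take $M(W,e,1)$ with $W=\lceil\log n\rceil$. Since $s\leq W$, it has $m=O(\log^3n)$ cells. Give a cell $z$ the size $N_z=\lfloor\nu\cdot\mathrm{mass}(z)\rfloor$, where $\nu$ is chosen so that $\lambda\nu\sum_z\mathrm{mass}(z)=n$. As $4^t>n$, the last link is empty.

For each cell, draw $N_z$ independent pairs, each consisting of a uniform run number in $\{1,\dots,d_c\}$ and a random bead. For each nonempty row or column, draw a word of length $\sum N_z$ with letter probabilities $p_c$ or $q_c$.

The desired letter counts $N_z$ are within $O(1)$ of their means, so they are all attained with probability at least $n^{-O(m)}$. The total size of the beads has mean $n+O(m)$. By the local limit theorem, it equals $n$ with probability of order $n^{-1/2}$.

Each successful outcome has probability $\rho^n$, because $dp_cq_c/d_c=1$. By Lemma 7.1 it defines an element of $\mathcal C_n$. This element, together with the $O(m)$ lines separating rows, columns and run numbers, determines the outcome: the beads with a given cell and run number are the $\oplus$-components of their union. So each element arises at most $n^{O(m)}$ times. ∎

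### 7.3. All entries of the list are equally likely

Let $\mathcal V(W,i)\subseteq\mathcal C$ be the set of permutations $\kappa[\beta]$ such that $\kappa$ has a gridding by $M(W,e,i)$ with a full box in every main cell.

**Lemma 7.3.** *The sets $\mathcal V(W,i)$ are disjoint, and the number of elements of size $n$ in $\mathcal V(W,i)$ does not depend on $i$.*

*Proof.* The coloured points of $\kappa$ are the flags of $\sigma=\kappa[\beta]$, so $\sigma$ determines the boxes. Each main cell contains exactly one full box. The colour of this box gives its row and column indices modulo $53$. Sorting these boxes in both directions therefore recovers the main part of the diagram, and hence $(W,i)$.

Choose reference points in these boxes as in Section 5. The cell of any point of $\sigma$ is near it, so it is determined by Lemma 2.3(2).

The diagrams $M(W,e,i)$ and $M(W,e,i')$ differ only in the order of their rows. Reordering the rows of $\sigma$ accordingly preserves its size, its beads and the content of each cell. It also preserves full boxes, which depend only on these contents. This is the required bijection. ∎

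### 7.4. Conclusion

Call $\sigma\in\mathcal C_n$ *typical* if $\sigma=\kappa[\beta]$, where:

- $\kappa$ is $n$-regular;
- the beads over each filled box $\overline X$ have total size within $C_1n^{0.6}$ of $\lambda|\overline X|$, for a large constant $C_1$;
- all other beads have total size at most $n^{0.6}$.

Normalize the sum (2) into a probability. Given $\kappa$, the beads are then independent, and their sizes have exponential tails. If $|\kappa|<n^{0.9}$, total size $n$ has probability $\exp(-\Omega(n))$. If $\kappa$ is $n$-regular, Bernstein's inequality shows that the two conditions on beads fail with probability $\exp(-\Omega(n^{0.2}))$.

By Propositions 4.1 and 6.1 and Corollary 4.3, the number of atypical elements of $\mathcal C_n$ is $O(\rho^{-n}\exp(-\delta n^{0.1}))$. By Lemma 7.2, a uniform element $\boldsymbol\sigma_n$ of $\mathcal C_n$ is typical with probability tending to $1$.

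Let $\sigma$ be typical. By Proposition 5.1 and Lemma 7.1, it lies in some $\mathcal V(W,i)$, where $W$ and $s$ tend to infinity uniformly. For $1\leq k\leq s$, let $Y_k$ be the set of its points in main links with both ends in $Q_k$. There are $3W^2-O(W)$ such links for each $k$, and $O(W^2)$ other main links in total. Each main cell holds $(1+o(1))\lambda N$ points of $\sigma$, and the tail holds $O(N)$. Therefore
$$|Y_k|=(1+o(1))\,n/s\quad\text{uniformly in }k.$$
Points in distinct sets $Y_k$ are arranged as in the entry $\alpha_i$ of $L_{e,s}$. So for every fixed $\pi$,
$$\widetilde{\mathrm{occ}}(\pi,\sigma)=\widetilde{\mathrm{occ}}(\pi,\alpha_i)+o(1).$$

By Lemma 7.3, the index $i$ of $\boldsymbol\sigma_n$ is uniform given $W$. Hence
$$\mathbb E[\widetilde{\mathrm{occ}}(\pi,\boldsymbol\sigma_n)]=\sum_W\mathbb P\Big(\boldsymbol\sigma_n\in\bigcup_i\mathcal V(W,i)\Big)\,\frac1{s(W)}\sum_{\alpha\in L_{e,s(W)}}\widetilde{\mathrm{occ}}(\pi,\alpha)+o(1).$$
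Since $W\to\infty$ in probability, Lemma 2.1 gives (1). This proves Theorem 1.3, and with it Theorem 1.1. ∎

## Appendix A. Combinatorial toolbox

### A.1. Standard facts

**(F1)** For each pattern, at most $L^n$ permutations of size $n$ avoid it, for some constant $L$ [18]. The number of simple permutations of size $n$ is asymptotic to $\exp(-2)\,n!$ [2].

**(F2)** There are at most $k^{2n}$ ways to interleave $k$ given permutations of total size $n$, in positions and in values. Consequently, classes built from proper classes by finitely many interleavings and inflations grow at most exponentially. By (F1), each of them avoids a simple pattern.

**(F3)** A simple permutation of size $n\geq6$ contains one of size $n-1$ or $n-2$ [19].

**(F4)** In the substitution decomposition tree of a permutation [1], the intervals that are inflations of simple permutations are the nodes with simple labels. They are therefore nested or disjoint. The points of any occurrence of a simple pattern lie in distinct children of one such node.

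### A.2. Reaching an interval with few points

The next lemma is a version of the pin sequence argument of [11, 12].

**Lemma A.1.** *Let $S$ be a set of at least two points of $\sigma$, let $J$ be the smallest interval containing it, and let $h\geq4$. There is a set $S'$ with $S\subseteq S'\subseteq J$ and $|S'|\leq|S|+6h$ such that:*

1. *in any subset of $\sigma$ containing $S'$, every interval containing $S$ contains $S'$;*
2. *either $S'$ has the rectangle of $J$, or $S'$ has at least $h$ descents and contains a simple pattern of size at least $h$.*

*Proof.* Put $S_0=S$. For odd $k$, obtain $S_k$ by adding the highest and lowest points of $\sigma$ in the position range of $S_{k-1}$. For even $k$, add the leftmost and rightmost points in its value range. Take $S'=S_{2h+2}$. Item 1 is clear.

If some step $k\geq2$ leaves the rectangle unchanged, it is the rectangle of $J$. Suppose this does not happen. A point enlarging the rectangle at step $k+1\geq3$ was not available at step $k-1$. So it lies, horizontally or vertically, between the rectangle of $S_{k-1}$ and a point enlarging it at step $k$.

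Working backwards gives $2h+1$ points forming a proper pin sequence: from the third on, each lies outside the rectangle of the earlier ones and separates its predecessor from the rest. By [12, Theorem 3.4], such a sequence becomes simple after deleting at most one point.

Finally, each odd step from $3$ to $2h+1$ creates a non-monotone triple within the range of positions gained at the previous step. This gives $h$ distinct descents. ∎

### A.3. Permutations with too few runs

**Lemma A.2.** *Let $E_k(N)$ count the permutations of size $N$ with at most $k-1$ runs. Then $\sum_{N\geq1}E_k(N)k^{-N}\to0$ as $k\to\infty$.*

*Proof.* Words of length $N$ on $k-1+j$ letters correspond to permutations cut into $k-1+j$ increasing factors, possibly empty. A permutation counted by $E_k(N)$ has at least $\binom{N+j}{j}$ such cuts. Taking $j=0,1,2$, and using also $E_k(N)\leq N!$, we get
$$\frac{E_k(N)}{k^N}\leq\min\Big(\frac{N!}{k^N},\ \frac{2\exp(N/k)}{N^2},\ \frac1N,\ \exp(-N/k)\Big).$$
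Use these four bounds, in order, on the ranges of $N$ separated by $k$, $k\log k$ and $k(\log k+\sqrt{\log k})$. The contributions are $O(1/k)$, $O(1/\log^2k)$, $O(1/\sqrt{\log k})$ and $O(\exp(-\sqrt{\log k}))$. ∎

## References

1. M. H. Albert, M. D. Atkinson. Simple permutations and pattern restricted permutations. *Discrete Math.* 300 (2005).
2. M. H. Albert, M. D. Atkinson, M. Klazar. The enumeration of simple permutations. *J. Integer Seq.* 6 (2003).
3. N. Alshammari, D. Bevan. On the asymptotic enumeration and limit shapes of monotone grid classes of permutations. arXiv:2408.00607.
4. F. Bassino, M. Bouvel, V. Féray, L. Gerin, A. Pierrot. The Brownian limit of separable permutations. *Ann. Probab.* 46 (2018).
5. F. Bassino, M. Bouvel, V. Féray, L. Gerin, M. Maazoun, A. Pierrot. Universal limits of substitution-closed permutation classes. arXiv:1706.08333.
6. F. Bassino, M. Bouvel, V. Féray, L. Gerin, M. Maazoun, A. Pierrot. Scaling limits of permutation classes with a finite specification: a dichotomy. arXiv:1903.07522.
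7. D. Bevan. Growth rates of permutation grid classes, tours on graphs, and the spectral radius. *Trans. Amer. Math. Soc.* 367 (2015).
8. J. Borga, M. Bouvel, V. Féray, B. Stufler. A decorated tree approach to random permutations in substitution-closed classes. *Electron. J. Probab.* 25 (2020).
9. J. Borga, V. Féray, P. Winkler. Permutons. arXiv:2611.12104.
10. J. Borga, E. Slivken. Square permutations are typically rectangular. *Ann. Appl. Probab.* 30 (2020).
11. R. Brignall. Wreath products of permutation classes. *Electron. J. Combin.* 14 (2007).
12. R. Brignall, S. Huczynska, V. Vatter. Decomposing simple permutations, with enumerative consequences. *Combinatorica* 28 (2008).
13. S. Garrabrant, I. Pak. Permutation patterns are hard to count. *Proc. SODA* (2016).
14. L. Gayral, M. Sablik, S. Taati. Characterisation of the set of ground states of uniformly chaotic finite-range lattice models. arXiv:2302.07326.
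15. B. Hellouin de Menibus, M. Sablik. Characterisation of sets of limit measures after iteration of a cellular automaton on an initial measure. arXiv:1301.1998.
16. M. Hochman, T. Meyerovitch. A characterization of the entropies of multidimensional shifts of finite type. *Ann. of Math.* 171 (2010).
17. C. Hoppen, Y. Kohayakawa, C. G. Moreira, B. Ráth, R. M. Sampaio. Limits of permutation sequences. *J. Combin. Theory Ser. B* 103 (2013).
18. A. Marcus, G. Tardos. Excluded permutation matrices and the Stanley–Wilf conjecture. *J. Combin. Theory Ser. A* 107 (2004).
19. J. H. Schmerl, W. T. Trotter. Critically indecomposable partially ordered sets, graphs, tournaments and other binary relational structures. *Discrete Math.* 113 (1993).
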